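# A Chvátal–Erdős theorem for digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $10^5a^3$-strongly connected digraph with independence number at most $a$ has a Hamilton cycle. It was open whether any connectivity depending only on $a$ suffices, a question going back to Jackson and Ordaz. The cycle can be made to contain $k$ prescribed disjoint arcs at an additional cost of $40k$ in the connectivity.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs; cycles of length two are allowed. Paths and cycles are directed unless stated otherwise. A vertex set is *stable* if it spans no arc, and $\alpha(D)$ is the largest size of a stable set. A digraph is *$\kappa$-strong* if it has more than $\kappa$ vertices and stays strongly connected after deleting any set of fewer than $\kappa$ vertices.

Chvátal and Erdős [5] proved that a graph on at least three vertices is Hamiltonian if its connectivity is at least its independence number. For digraphs, even the qualitative analogue has been open.

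> **Question** (see Jackson and Ordaz [10]; Kühn and Osthus [12, Question 9]). Is there a function $f_0$ such that every $f_0(a)$-strong digraph $D$ with $\alpha(D)\le a$ has a Hamilton cycle?

### Previous results

The case $a=1$ is Camion's theorem [3]. Liu and Zhou [14] record the question as open in 2026, and to my knowledge it was open for every $a\ge2$. Weaker conclusions were known:

- The vertices of any digraph can be partitioned into at most $\alpha$ paths (Gallai and Milgram [7]).
- A strong digraph with $\alpha\le2$ has a Hamilton path (Chen and Manalastas [4]).
- A nontrivial strong digraph is covered by $\alpha$ cycles, which may overlap (Bessy and Thomassé [2]).

Hamilton cycles were known under a stronger hypothesis. Let $\alpha_2(D)\ge\alpha(D)$ be the largest size of a set spanning no 2-cycle, and define $f_2$ like $f_0$, with $\alpha_2$ in place of $\alpha$. Jackson [9] proved $f_2(a)\le2^a(a+2)!$. Ai and Shi [1] obtained $12000a^2$, and Li and Ning [13] obtained a bound within a polylogarithmic factor of linear. These results say nothing about oriented graphs, where $\alpha_2(D)=|V(D)|$.

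### New results

**Theorem 1.** *Let $a\ge1$ and $k\ge0$ be integers, and let $D$ be a $(10^5a^3+40k)$-strong digraph with $\alpha(D)\le a$. Then every set of $k$ pairwise vertex-disjoint arcs of $D$ lies in a Hamilton cycle.*

Taking $k=0$ answers the question. The least possible function satisfies
$$a\le f_0(a)\le 10^5a^3,$$
where the lower bound comes from $K_{a-1,a}$ with every edge replaced by a 2-cycle. We do not determine the order of growth of $f_0$. For the smaller function $f_2$, the bound of [13] remains the better one.

**Corollary 2.** *Let $D$ be $(10^5a^3+80)$-strong with $\alpha(D)\le a$. Then $D$ has a Hamilton path from any vertex $x$ to any other vertex $y$. Moreover, for any distinct $x_1,y_1,x_2,y_2$, its vertices can be partitioned into an $x_1$–$y_1$ path and an $x_2$–$y_2$ path.*

*Proof.* Adding arcs preserves the hypotheses. Add and prescribe the arc $yx$, or the arcs $y_1x_2$ and $y_2x_1$. Then delete the prescribed arcs from the Hamilton cycle given by Theorem 1. ∎

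Without a bound on $\alpha$, no connectivity guarantees two disjoint paths with prescribed ends, even non-spanning ones (Thomassen [16]).

### The idea and its sources

The Gallai–Milgram theorem supplies few paths but little control over them. De Paula Silva, Nunes da Silva and Lee [6] disproved a conjecture of Berge about such control. They oriented the complement of an odd cycle along a linear order, so that the index increases along every path, and showed that this is the only obstruction for those underlying graphs.

A similar obstruction arises here: in a one-way order, a vertex can be adjacent to almost everything and still be hard to enter. We order an arbitrary digraph by in-degree and show that vertices which are hard to enter must send many arcs against the order. This confines them to $O(a)$ sparse levels (Lemma 8). We then push the endpoints of a Gallai–Milgram partition monotonically through the levels until none is left there.

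From the work of Kühn, Lapinskas, Osthus and Patel [11] on tournaments (see also Pokrovskiy [15]) we borrow three ideas: almost-dominating sets built from vertices of small degree, switches, and the absorption of a Gallai–Milgram partition. Their constructions use the adjacency of every pair of vertices. Sections 3–5 provide replacements built along paths of the underlying undirected graph.

## 2. Preliminaries

Throughout, $D$ is $\kappa$-strong with $\kappa\ge1$, and $\alpha(D)\le a$. All in-degrees and out-degrees are therefore at least $\kappa$. Reversing all arcs preserves these assumptions, so each statement has a *dual*.

We use Menger's theorem in this form: in a $t$-strong digraph, for any disjoint $t$-sets $S,T$, there are $t$ vertex-disjoint paths from $S$ to $T$.

A subdigraph is *linear* if all its in-degrees and out-degrees are at most one. Its components are cycles and paths, and a path may be a single vertex. Its *starts* are its vertices of in-degree zero, and its *ends* are those of out-degree zero.

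A *square* consists of four distinct vertices, two *inputs* and two *outputs*, together with all four arcs from the inputs to the outputs.

The first lemma is the standard strong form of the Gallai–Milgram theorem.

**Lemma 3.** *If a set $U$ is partitioned into paths, then it can be partitioned into at most $a$ paths without creating a new start or a new end.*

*Proof.* We show by induction on $|U|$ that $p>a$ paths can be replaced by $p-1$ paths in this way. There is an arc $uv$ between two ends. If $v$ is a one-vertex path, append it to $u$.

Otherwise let $v^-$ be the predecessor of $v$. Delete $v$ and apply induction. Exactly one of the $p$ ends is lost, so $u$ or $v^-$ is still an end. Append $v$ to $v^-$ if $v^-$ is an end, and to $u$ otherwise. ∎

**Lemma 4.**

1. *Every set of $3a+1$ vertices contains a vertex with two in-neighbours in the set.*
2. *Every set of $9a^2$ vertices contains a square.*
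3. *Give the vertices of a set $U$ positive weights. There is a stable set $J\subseteq U$ such that the vertices of $U\setminus J$ with no in-neighbour in $J$ carry at most half of the total weight.*

*Proof.* By Turán's theorem, any $n$ vertices span at least $n(n/a-1)/2$ arcs. For $n=3a+1$ this exceeds $n$, which gives (1).

For $n=9a^2$, the average in-degree inside the set is at least $4a$. By convexity,
$$\sum_v\binom{d^-(v)}2\ge n\binom{4a}2>\binom n2,$$
with degrees taken inside the set. So some pair has two common out-neighbours, which gives (2).

Part (3) is known; see [8]. Write $w$ for the weight and take neighbourhoods inside $U$. Since
$$\sum_v w(v)\bigl(w(N^+(v))-w(N^-(v))\bigr)=0,$$
some $v$ has $w(N^+(v))\ge w(N^-(v))$. Put $v$ in $J$, delete $v$ and all its neighbours, and repeat on the remaining set. At each step, $v$ and its out-neighbours carry at least half of the deleted weight. ∎

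## 3. Chains

Directed distances in $D$ can be arbitrarily large. However, an induced path in the underlying graph has at most $2a$ vertices. The next lemma follows such paths and inserts a small gadget at each step, chosen according to the directions of the two adjacent arcs.

Write $u\sim_+v$ if $uv$ is an arc, and $u\sim_-v$ if $vu$ is an arc. A *pattern* is an element of $\{+,-\}^2$. Suppose that for each pattern we are given a family of *cells*. A cell is a triple $(Q,p,q)$ with $p,q\in Q\subseteq V(D)$, possibly with $p=q$.

An *$(s,s')$-chain from $u$ to $u'$* consists of pairwise disjoint cells $(Q_i,p_i,q_i)$, $1\le i\le\ell$, and signs $s=s_0,s_1,\dots,s_\ell=s'$, such that the $i$th cell has pattern $(s_{i-1},s_i)$ and
$$u\sim_{s_0}p_1,\qquad q_i\sim_{s_i}p_{i+1}\quad(1\le i<\ell),\qquad q_\ell\sim_{s_\ell}u'.$$
The arcs specified here are the *joining arcs* of the chain.

**Lemma 5.** *Suppose every set of $b$ vertices contains a cell of each pattern. Let $u,u'$ be distinct vertices of a set $R$, and suppose $\kappa\ge|R|+16ab$. Then for any signs $s,s'$ there is an $(s,s')$-chain from $u$ to $u'$ with at most $2a$ cells, all disjoint from $R$.*

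*Proof.* Put $t=8ab$. Choose disjoint $t$-sets $S,T$ outside $R$ such that $u\sim_s z$ for all $z\in S$ and $z\sim_{s'}u'$ for all $z\in T$. By Menger's theorem, $D-R$ has $t$ disjoint paths from $S$ to $T$. Shorten each, within its own vertex set, to an induced path of the underlying graph with the same endpoints. Each now has at most $2a$ vertices.

Traverse these paths from $S$ to $T$. Give an edge the sign $+$ if its forward arc is present, and $-$ otherwise. Each vertex then has an incoming and an outgoing sign, where first vertices get incoming sign $s$ and last vertices get outgoing sign $s'$. This pair is the pattern of the vertex. Let $L_i$ be the set of $i$th vertices of the paths.

Call $z\in L_i$ *reached* if there is an initial part of a chain, starting from $u$ with sign $s$, such that:

- it has $i$ cells, with $Q_h\subseteq L_h$ for every $h\le i$;
- $q_i=z$, and $s_i$ is the outgoing sign of $z$.

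The sets $L_h$ are disjoint, so we are done if the last vertex of some path is reached.

Suppose not, and take the first unreached vertex of each path. Among these $8ab$ vertices, some $b$ have the same position $i$ and the same pattern. They contain a cell $(Q,p,q)$ of that pattern. If $i=1$, this cell alone shows that $q$ is reached. If $i>1$, the predecessor of $p$ on its path is reached, and appending the cell to its partial chain shows that $q$ is reached. Both cases contradict the choice of $q$. ∎

## 4. Flexible matchings

A *perfect matching from $X$ to $Y$*, for disjoint sets $X,Y$, is a set of disjoint arcs directed from $X$ to $Y$ that covers $X\cup Y$.

**Lemma 6.** *Let $K\subseteq R\subseteq V(D)$, with $1\le|K|\le5a+1$ and $\kappa\ge|R|+60a^2$. There are disjoint sets $H,W$ with*
$$K\subseteq H,\qquad (H\cup W)\cap R=K,\qquad |H\cup W|\le55a,$$
*such that for every $h\in H$ there is a perfect matching from $H\setminus\{h\}$ to $W$.*

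*Proof.* A *link with $r$ steps* is a sequence of distinct vertices with arcs
$$u_0\to v_1\leftarrow u_1\to v_2\leftarrow\cdots\to v_r\leftarrow u_r.$$
To find links, apply Lemma 5 with $b=a+1$ and the following cells:

- a single vertex, for the patterns $(+,-)$ and $(-,+)$;
- two vertices with $q\to p$, for $(+,+)$;
- two vertices with $p\to q$, for $(-,-)$.

A $(+,-)$-chain is then a link. So any two vertices of a set $R'$ are joined by a link with at most $4a$ interior vertices, all outside $R'$, provided that $\kappa\ge|R'|+32a^2$.

**Construction.** Start with $H$ consisting of one vertex of $K$, and $W=\emptyset$. For each other $e\in K$ in turn, take a shortest link from a vertex of $H$ to $e$ whose interior avoids $R\cup H\cup W$. Add its vertices $u_1,\dots,u_r$ to $H$ and $v_1,\dots,v_r$ to $W$. At most $5a\cdot4a=20a^2$ vertices outside $R$ are ever used, so these links exist.

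Ignoring directions, the links form a tree on $H\cup W$. Every arc of the tree goes from $H$ to $W$, and every vertex of $W$ has degree two. Root the tree at $h\in H$ and match every other vertex of $H$ to its parent. This is the required perfect matching.

**Size.** On each link mark $u_4,u_8,\dots$. We claim that at most $3a$ vertices are marked.

Otherwise take $3a+1$ marked vertices. For each of them, say $g$, choose $g^1,g^2$ outside the final set $R\cup H\cup W$ with $g\to g^1\leftarrow g^2$, all choices being distinct. By Lemma 4(1), two of the vertices $g^2$ have a common out-neighbour $z$ among the others. This gives a three-step link
$$g\to g^1\leftarrow g^2\to z\leftarrow h^2\to h^1\leftarrow h$$
between two marked vertices, with interior outside $R\cup H\cup W$.

Say $h$ was added after $g$, as the vertex $u_j$ of a link $L$. If $g$ belonged to $H$ before $L$ was chosen, replace the first $j\ge4$ steps of $L$ by the new link. Otherwise $g=u_i$ on $L$ with $j-i\ge4$, and we replace the steps between $u_i$ and $u_j$. Either way $L$ was not shortest, which proves the claim.

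There are at most $5a$ links, and a link with $r$ steps has at least $(r-3)/4$ marks. Hence $|W|\le4\cdot3a+3\cdot5a=27a$. Since $|H|=|W|+1$, the size bound follows. ∎

## 5. Frames

A *frame* is a linear subdigraph $\Phi$ together with a family of vertex-disjoint squares, each having two disjoint arcs in $\Phi$. The *pieces* of the frame are the weak components of the union of $\Phi$ and all arcs of its squares. A frame with one piece is *connected*.

**Lemma 7.**

1. *Let $X,Y$ be disjoint nonempty sets with $\kappa\ge5|X\cup Y|+288a^3$. There is a connected frame $\Phi$ on at most $5|X\cup Y|+144a^3$ vertices in which every vertex of $X$ is an end and every vertex of $Y$ is a start.*
2. *Let $\Phi$ be a connected frame. Suppose $F\supseteq\Phi$ is a spanning union of disjoint cycles, each meeting $V(\Phi)$. Then $D$ has a Hamilton cycle containing all arcs of $F$ that are not in $\Phi$.*

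*Proof.* (1) We use Lemma 5 with $b=9a^2$ and the following cells, which exist by Lemma 4(2):

- a single vertex, for $(+,+)$ and $(-,-)$;
- a square with inputs $p,q$, for $(+,-)$;
- a square with outputs $p,q$, for $(-,+)$.

To *add a chain* to a frame, add its squares to the family, and put its joining arcs and two disjoint arcs of each square in $\Phi$. This uses at most $8a$ new vertices. Each of them gets in-degree and out-degree at most one in $\Phi$.

Start with the vertices of $X\cup Y$ as isolated pieces. We first merge the pieces arising from $Y$. We maintain that each such piece has an end, and we never add an arc entering an old vertex.

Suppose there are at least $9a^2$ such pieces. Choose an end $u$ in each of $9a^2$ of them, and choose distinct unused out-neighbours $u^*$ of these ends. The vertices $u^*$ contain a square, with inputs $u^*$ and $v^*$, say. Add this square, putting two disjoint arcs of it in $\Phi$, together with $uu^*$ and $vv^*$. This merges two pieces using four new vertices. The outputs of the square are ends of the merged piece.

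When fewer than $9a^2$ such pieces remain, merge two at a time by adding a $(+,-)$-chain between their ends. Such a chain contains a cell of pattern $(+,-)$, whose outputs are ends of the merged piece.

We obtain one piece that contains $Y$ and has an end. Dually, merge the vertices of $X$ into one piece that has a start, never adding an arc leaving an old vertex. Finally, add a $(+,+)$-chain from an end of the first piece to a start of the second.

No arc of $\Phi$ enters $Y$ or leaves $X$. We used at most $|X\cup Y|$ four-vertex merges and at most $18a^2$ chains, which gives the size bound. Since $16ab=144a^3$, the assumed connectivity suffices at every step.

(2) Form a multigraph whose vertices are the cycles of $F$. For each square, join the cycles containing its two arcs of $\Phi$. This multigraph is connected, because the frame is connected and meets every cycle.

Take a spanning tree. For each of its edges in turn, replace the two $\Phi$-arcs of the corresponding square by the other two arcs of that square. The squares are disjoint and the chosen edges form a tree, so each replacement merges two different current cycles. One cycle remains at the end. ∎

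## 6. Ordering by in-degree

Put $m=7a^2$.

**Lemma 8.** *For every $R\subseteq V(D)$ there are disjoint sets $E_1,\dots,E_{6m}$ outside $R$, each of size at most $5a$, with the following property. Call a vertex outside $R\cup\bigcup_iE_i$ exceptional if more than $2m$ of the sets $E_i$ contain no in-neighbour of it. Then the exceptional vertices can be partitioned into at most $6a$ classes $Z_j$, with positive numbers $d_j$, such that*
$$|Z_j|\le\frac{d_j}{48a}\qquad\text{and}\qquad d^-(v)\ge d_j\quad\text{for all }v\in Z_j.$$

*Proof.* **Levels.** Order $V(D)\setminus R$ by nondecreasing in-degree in $D$. Start with empty sets $I_1,\dots,I_{6m}$. Go through the vertices in order, and put each in the first $I_i$ containing no neighbour of it, if there is one. The sets $I_i$ are stable, so their union $I$ has at most $6am$ vertices. List them in order as $e_1,e_2,\dots$.

Let $U$ be the set of vertices outside $R\cup I$ for which more than $2m$ of the sets $I_i$ contain no in-neighbour. Every $v\in U$ has an earlier neighbour in each $I_i$. So it has more than $2m$ earlier out-neighbours in $I$.

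If exactly $p$ vertices of $I$ precede $v\in U$, put $v$ in $U_j$, where $j=\lfloor p/m\rfloor$. Thus $2\le j\le6a$. For nonempty $U_j$, put $d_j=d^-(e_{jm})$.

Every $v\in U_j$ satisfies $d^-(v)\ge d_j$. It also has at least $m$ out-neighbours among $e_1,\dots,e_{jm}$, each of which has in-degree at most $d_j$. Counting these arcs gives $m|U_j|\le jm\,d_j$, so
$$|U_j|\le6a\,d_j.$$

**Thinning the levels.** We use multiplicative weights. Give each vertex of $U_j$ weight $1/d_j$. The total weight is at most $36a^2$. Start with $U$ as the pool, and perform rounds $i=1,\dots,6m$.

In round $i$, apply Lemma 4(3) four times, each time to the pool vertices that have not been chosen and have no chosen in-neighbour in this round. This gives a subset $J_i$ of the pool with $|J_i|\le4a$. The other pool vertices with no in-neighbour in $J_i$ carry at most $1/16$ of the pool's weight. Multiply their weights by $16$, and remove $J_i$ from the pool. The total weight at most doubles.

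Put $E_i=I_i\cup J_i$. Every exceptional vertex belongs to $U$, stays in the pool, and has its weight multiplied more than $2m$ times. Let $Z_j$ be the set of exceptional vertices in $U_j$. Then
$$\frac{|Z_j|}{d_j}\le\frac{36a^2\,2^{6m}}{16^{2m}}=\frac{36a^2}{4^{7a^2}}\le\frac1{48a}.\qquad∎$$

## 7. Proof of Theorem 1

Let $\kappa=10^5a^3+40k$, and let $M$ be the set of prescribed arcs.

### Step 1: absorbers

Apply Lemma 8 with $R=V(M)$ to obtain $E_1,\dots,E_{6m}$. Call its exceptional classes *start classes*. Apply its dual with $R=V(M)\cup\bigcup_iE_i$ to obtain $A_1,\dots,A_{6m}$, and call its exceptional classes *end classes*. Choose disjoint arcs $x_iy_i$, $1\le i\le6m$, avoiding $V(M)$ and all the sets $E_i,A_i$.

For each $i$, apply Lemma 6 with $K=E_i\cup\{x_i\}$ to obtain $H_i,W_i$. Apply its dual with $K=A_i\cup\{y_i\}$ to obtain $H_i',W_i'$. In each application, let $R$ consist of $V(M)$, all the sets $K$, and the sets already constructed. At most
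$$12m\cdot55a+2k=4620a^3+2k$$
vertices are used in total, so the connectivity suffices.

Put $X_i=H_i\cup W_i'$ and $Y_i=W_i\cup H_i'$. These sets have two properties.

**(A1)** There is a perfect matching $M_i$ from $X_i$ to $Y_i$. Indeed, match $H_i\setminus\{x_i\}$ to $W_i$, match $W_i'$ to $H_i'\setminus\{y_i\}$, and add $x_iy_i$.

**(A2)** For all $e\in E_i$ and $f\in A_i$, there is a perfect matching from $X_i\setminus\{e\}$ to $Y_i\setminus\{f\}$. Indeed, match $H_i\setminus\{e\}$ to $W_i$, and $W_i'$ to $H_i'\setminus\{f\}$.

### Step 2: a frame and a first cover

Let $X$ consist of all the $X_i$ and the tails of the arcs of $M$. Let $Y$ consist of all the $Y_i$ and the heads of the arcs of $M$. Take a connected frame $\Phi$ for $X,Y$ from Lemma 7(1), and put $B=V(\Phi)$. Then $|B|\le24000a^3+10k$, so
$$\kappa\ge4|B|+4.\tag{1}$$

Let $\Psi=\Phi\cup M\cup\bigcup_iM_i$. This is a linear subdigraph on $B$, because $\Phi$ has no arc leaving $X$ or entering $Y$. It has no isolated vertices. So its set $S$ of starts and its set $T$ of ends are disjoint and have equal size.

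Call a spanning linear subdigraph of $D$ a *cover* if:

- it contains $\Psi$;
- each of its cycles meets $B$;
- it has no start or end in $B$.

A path component of a cover is *attached* if it meets $B$, and *free* otherwise.

By Menger's theorem, there are $|S|$ disjoint paths from $T$ to $S$ avoiding $B\setminus(S\cup T)$. Together with $\Psi$, they form disjoint cycles that cover $B$, and each of these cycles meets $B$. Add every remaining vertex as a one-vertex path. This is a cover with no attached paths.

### Step 3: moving the endpoints through the levels

List the start classes and end classes together as $Z_1,\dots,Z_r$, where $r\le12a$, so that their associated numbers satisfy $d_1\le\dots\le d_r$. A start class may intersect an end class.

A cover is *$j$-clean* if, among $Z_1,\dots,Z_j$, no start class contains a start of the cover and no end class contains an end of the cover.

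**Claim.** *For $0\le j\le r$ there is a $j$-clean cover with at most $ja$ attached paths.*

*Proof.* Step 2 gives the case $j=0$. Take a $(j-1)$-clean cover with at most $(j-1)a$ attached paths. By duality, assume that $Z_j$ is a start class. Put $Z=Z_1\cup\dots\cup Z_j$. Then
$$|Z|\le12a\cdot\frac{d_j}{48a}=\frac{d_j}4.\tag{2}$$

Apply Lemma 3 to the union of the free paths. The result is a $(j-1)$-clean cover with at most $a$ free paths. Call a path component *active* if it is attached or its start lies in $Z_j$. There are at most $ja$ active paths.

Suppose a path component $P$ has its start $\sigma$ in $Z_j$. We modify the cover so that:

- $\sigma$ is no longer a start;
- every new start or end lies outside $Z\cup B$;
- the number of active paths does not increase.

Repeating this modification proves the claim.

Write $w^+$ for the successor of $w$ in the current cover, if it has one. An instruction to delete $ww^+$ is ignored when $w$ is an end. Call an in-neighbour $w$ of $\sigma$ in $D$ *usable* if neither $w$ nor its successor, if any, lies in $Z\cup B$.

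At most $2|Z|+2|B|$ in-neighbours are unusable. Since $d^-(\sigma)\ge\max(d_j,\kappa)$, inequalities (1) and (2) give
$$d^-(\sigma)\ge\frac{d_j}2+\frac\kappa2\ge2|Z|+2|B|+2.$$
So there are at least two usable vertices. One of the following cases applies.

*Case 1: a usable vertex $w$ lies on a cycle.* Delete $ww^+$ and add $w\sigma$. The cycle and the active path $P$ become a single path, starting at $w^+$.

*Case 2: a usable vertex $w$ lies on a path component $P'\ne P$.* Delete $ww^+$ and add $w\sigma$. This replaces $P$ and $P'$ by at most two paths. If $P'$ was active, the number of active paths cannot increase. If $P'$ was not active, its part starting at $w^+$, if nonempty, is free and starts outside $Z$. So in that case at most one of the new paths is active.

*Case 3: two usable vertices $w,w'$ lie on $P$, in this order.* Delete $w'(w')^+$ and add $w'\sigma$. This replaces $P$ by a cycle $C$ and at most one path. If $C$ meets $B$, keep it. Otherwise also delete $ww^+$. This turns $C$ into a free path from $w^+$ to $w$, which is not active.

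In every case, no arc incident with $B$ changes, every remaining cycle meets $B$, and every new start or end is outside $Z\cup B$. So the result is a cover with the three required properties. ∎

### Step 4: closing the cycle

Take the $r$-clean cover given by the claim, and apply Lemma 3 to its free paths once more. We obtain an $r$-clean cover with at most
$$12a^2+a\le2m$$
path components.

Consider one of them, with start $\sigma$ and end $\tau$. Both vertices lie outside $B$, and hence outside $V(M)$ and all the sets $E_i,A_i$. By cleanness, $\sigma$ has an in-neighbour in all but at most $2m$ of the $E_i$. Likewise, $\tau$ has an out-neighbour in all but at most $2m$ of the $A_i$. At least $2m$ of the $6m$ indices therefore satisfy both conditions. So we can greedily assign distinct such indices to the path components.

For a path from $\sigma$ to $\tau$ with index $i$, choose $e\in E_i$ and $f\in A_i$ with $e\to\sigma$ and $\tau\to f$. Add these two arcs, and replace $M_i$ by the matching given by (A2). Make these changes for all path components simultaneously, and call the result $F$.

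Every vertex has in-degree and out-degree one in $F$, and $F$ contains $\Phi$ and $M$. Each cycle of $F$ either is a cycle of the cover or contains a new arc. Every new arc is incident with $B$, so every cycle of $F$ meets $B=V(\Phi)$.

By Lemma 7(2), $D$ has a Hamilton cycle containing all arcs of $F$ outside $\Phi$. These include the arcs of $M$, since no arc of $\Phi$ leaves $X$. This proves Theorem 1. ∎
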